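\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Tbar}{\overline{\mathcal{T}}}
\newcommand{\Am}{\mathsf{Am}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\hull}{hull}
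\DeclareMathOperator{\Hull}{Hull}
\DeclareMathOperator{\Mark}{Mark}
\DeclareMathOperator{\str}{str}

\title[Bounded cohomology of mapping class groups]
{Bounded cohomology of mapping class groups\\ via the Deligne--Mumford compactification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Morita conjectured that the Miller--Morita--Mumford classes of surface bundles are bounded. We prove this by determining all bounded classes: A real cohomology class of a mapping class group is bounded if and only if it extends to the Deligne--Mumford compactification of moduli space.
\end{abstract}

\maketitle

\section{Introduction}

Bounds for characteristic numbers of flat bundles in terms of the base go back to Milnor~\cite{milnor}. Gromov explained such bounds by showing that the primary characteristic classes of flat bundles with real algebraic structure group have bounded representatives~\cite{vbc}, and Morita conjectured the same for the characteristic classes of surface bundles~\cite{morita}.

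In the other direction, the vanishing theorem of Gromov and Ivanov \cite{vbc,ivanov} is an obstruction to boundedness. L\"oh and Sauer traced this obstruction back to the classifying space for the family of amenable subgroups~\cite{loehsauer}. We show that for mapping class groups it is the only obstruction, and that it has an algebro-geometric meaning:

\begin{thm}\label{thm:main}
Let $2g-2+n>0$, let $\Gamma$ be the pure mapping class group of the surface of genus~$g$ with $n$~punctures, and let $\alpha\in H^k(\Gamma;\R)\cong H^k(\cM_{g,n};\R)$. Then the following are equivalent.
\begin{enumerate}
\item The class $\alpha$ is bounded.
\item The class $\alpha$ is pulled back from the orbit space~$\Gamma\backslash E_{\Am}\Gamma$.
\item The class $\alpha$ extends to~$\Mbar_{g,n}$.
\item The class $\alpha$ has pure weight, i.e., $\alpha\in W_kH^k(\cM_{g,n};\R)$.
\end{enumerate}
More precisely, the comparison map of~$\Gamma$ is a composition
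\[ H^*_b(\Gamma;\R)\longrightarrow H^*(\Mbar_{g,n};\R)\longrightarrow H^*(\cM_{g,n};\R) \]
of a surjective map and the restriction map.
\end{thm}

Here, a class is \emph{bounded} if it lies in the image of the comparison map from bounded to ordinary cohomology. We write $\cM_{g,n}$ for the coarse moduli space of curves, $\Mbar_{g,n}$ for its Deligne--Mumford compactification, $W_*$ for Deligne's weight filtration, and $E_{\Am}\Gamma$ for the classifying space of the family of amenable subgroups~\cite{lueck}.

The odd Miller--Morita--Mumford classes come from the symplectic group and so are bounded by Gromov's theorem. As evidence for the even ones, Morita proved that all of these classes vanish rationally on amenable subgroups~\cite{morita}. To our knowledge, the even case has remained open; it is settled by Corollary~\ref{cor:morita}. Much of the other work on~$H_b^*(\Gamma;\R)$ concerns the kernel of the comparison map~\cite{bestvinafujiwara,fps}, which we do not determine. In degree~$2$, our surjectivity statement is closely related to the existence of quasi-morphisms that detect Dehn twists~\cite{endokotschick,bbf}.

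The model for our result is Mineyev's theorem that all classes of degree at least~$2$ of a hyperbolic group are bounded~\cite{mineyev}. The proof has three parts, all phrased in terms of tuples of pants decompositions. First, we cut tuples into pieces of bounded diameter in the curve graph. This adapts Mineyev's averaging procedure, with Bowditch's theorem on tight geodesics~\cite{bowditch} as a substitute for local finiteness (as in Kida's work on property~A~\cite{kida}). Second, we replace each piece by boundedly many tuples that either share a curve or belong to one of finitely many orbits. The idea of bounding norms by bounding supports through nerves is taken from Monod's work on buildings~\cite{monod}. Third, we treat tuples that share a curve by induction over the boundary strata, in the spirit of minimal models of modular operads~\cite{gnpr}.

Dually, we obtain a description of the homology classes with vanishing $\ell^1$-semi-norm:

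\begin{thm}\label{thm:mainl1}
Let $\Gamma$ be as in Theorem~\ref{thm:main} and let $\alpha\in H_k(\Gamma;\R)$. Then the following are equivalent.
\begin{enumerate}
\item We have $\|\alpha\|_1=0$.
\item The image of~$\alpha$ in~$H_k(\Mbar_{g,n};\R)$ is zero.
\item The image of~$\alpha$ in $\ell^1$-homology~$H_k^{\ell^1}(\Gamma;\R)$ is zero.
\end{enumerate}
\end{thm}

\subsection{Two non-examples}

The conditions in Theorem~\ref{thm:main} are not automatic, and their equivalence is sensitive to the group.

\begin{example}
In general, the comparison map of~$\Gamma$ is \emph{not} surjective, even for closed surfaces: For $g=3$, $g=5$, and $g\geq 7$, the group $H^{4g-6}(\cM_g;\R)$ has a non-zero graded piece of weight~$6g-6$~\cite{cgp}. Hence, it contains unbounded classes.
\end{example}

\begin{example}
The implication from~(3) to~(1) does \emph{not} pass to subgroups of finite index: Let $\Lambda<\mathrm{SL}_2(\Z)$ be a subgroup of finite index whose compactified modular curve has positive genus. The first cohomology of this curve injects into~$H^1(\Lambda;\R)$, whereas $H^1_b(\Lambda;\R)=0$.
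\end{example}

\subsection{Applications}

The \emph{Miller--Morita--Mumford class}~$e_i$ of an oriented surface bundle is the fibre integral of the $(i+1)$-st power of the vertical Euler class.

\begin{cor}[Morita's conjecture]\label{cor:morita}
Let $\Gamma_g$ be the mapping class group of the closed oriented surface of genus~$g\geq2$.
\begin{enumerate}
\item All classes~$e_i\in H^{2i}(\Gamma_g;\R)$ are bounded.
\item For every polynomial~$e$ in the~$e_i$ of cohomological degree~$k$, there is a constant~$C(g,e)$ with
\[ \bigl|\langle e(E),[B]\rangle\bigr|\leq C(g,e)\cdot\|B\| \]
for all oriented bundles~$E\to B$ of closed surfaces of genus~$g$ over oriented closed connected $k$-manifolds. Here, $\|B\|$ is the simplicial volume.
\item The comparison map of~$\Gamma_g$ is surjective in degrees~$k\leq(2g-2)/3$.
\end{enumerate}
\end{cor}
\begin{proof}
\emph{Ad~1.} Up to sign, $e_i$ is the restriction of Mumford's class~$\kappa_i$ on~$\Mbar_g$~\cite{mumford}. Thus, Theorem~\ref{thm:main} applies.

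\emph{Ad~2.} Cup products of bounded classes are bounded, and we can take the norm of a bounded representative of~$e$ for~$C(g,e)$.

\emph{Ad~3.} In this range, all classes are polynomials in the~$e_i$, by homological stability and the Madsen--Weiss theorem~\cite{wahl,madsenweiss}.
\end{proof}

Theorem~\ref{thm:main} also produces bounded classes that are not tautological. For instance, the cusp form of weight~$12$ defines a non-zero holomorphic $11$-form on~$\Mbar_{1,11}$~\cite{faberpandharipande}, whose real and imaginary parts give non-zero bounded classes in~$H^{11}(\cM_{1,11};\R)$.

\subsection{Notation}

From now on, all chains, cochains, and forms have real coefficients. A complex is \emph{acyclic} if it is non-empty and its reduced homology vanishes.

\subsection*{Organisation of this article}

Sections~\ref{sec:Hb}, \ref{sec:moduli}, and~\ref{sec:curves} contain the background on bounded cohomology, moduli spaces, and curve graphs. The two geometric steps are carried out in Sections~\ref{sec:cut} and~\ref{sec:fill}. We prove Theorem~\ref{thm:main} in Section~\ref{sec:mainproof} and Theorem~\ref{thm:mainl1} in Section~\ref{sec:l1}.

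\section{Preliminaries: bounded cohomology}\label{sec:Hb}

\subsection{Bounded cochains}

For a simplicial set~$Z$, we equip the chain complex~$C_*(Z)$ with the $\ell^1$-norm~$|\cdot|_1$, and we write $C_b^*(Z)\subset C^*(Z)$ for the bounded cochains. For a set~$P$, let $\Delta(P)$ be the simplicial set whose $k$-simplices are the tuples in~$P^{k+1}$.

\begin{prop}[\protect{\cite[Theorem~4.23]{frigerio}}]\label{prop:amenable}
Let $P$ be a non-empty $\Gamma$-set with amenable stabilisers and let $Z:=\Gamma\backslash\Delta(P)$. Then every orbit map $\Gamma\to P$ induces an isomorphism $H^*(C_b^*(Z))\cong H_b^*(\Gamma)$. In particular, the comparison map factors as
\[ H_b^*(\Gamma)\cong H^*(C_b^*(Z))\longrightarrow H^*(Z)\longrightarrow H^*(\Gamma). \]
\end{prop}

\begin{defi}[control]
A simplicial subset~$Z'\subset Z$ \emph{controls}~$Z$ if for every cocycle~$a$ on~$Z$ that is bounded on~$Z'$, there is a cochain~$b$ on~$Z$ that is bounded on~$Z'$ such that $a+db$ is bounded on all of~$Z$.
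\end{defi}

\subsection{Bounded forms}

Mapping classes can permute the components of a cut surface. We therefore need a commutative product and use Sullivan's algebra~$\Omega(Z)$ of polynomial forms~\cite[Section~10]{fht}. A form on~$Z$ is a family of polynomial forms~$\omega_s\in\Omega(\Delta^k)$, indexed by the $k$-simplices~$s$ of~$Z$ for all~$k$, that is compatible with faces and degeneracies. We call~$\omega$ \emph{bounded} if, for each~$k$, these forms lie in a bounded subset of a finite-dimensional subspace of~$\Omega(\Delta^k)$. The bounded forms constitute a differential graded subalgebra~$\Omega_b(Z)$, which is natural in~$Z$. We denote the forms vanishing on~$Z'\subset Z$ by~$\Omega(Z,Z')$.

Integration~$I$ maps forms to normalised cochains. Whitney's cochain map~$W$ in the opposite direction and Dupont's homotopy~$h$ satisfy $IW=\id$ and $\id-WI=dh+hd$~\cite{dupont}\cite[Section~3]{getzler}. All three maps are given on each simplex by a linear operator that only depends on the dimension. Hence, they preserve boundedness on any simplicial subset.

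The cross product $\Omega(Z_1)\otimes\Omega(Z_2)\to\Omega(Z_1\times Z_2)$ is injective, as one sees by restricting to products of simplices. We will treat it as an inclusion.

\begin{lem}\label{lem:forms}
Let $Z'\subset Z$ be simplicial sets.
\begin{enumerate}
\item The restrictions $\Omega(Z)\to\Omega(Z')$ and $\Omega_b(Z)\to\Omega_b(Z')$ are surjective.
\item If $Z'$ controls~$Z$ and if $\omega\in\Omega(Z)$ is closed and bounded on~$Z'$, then there is an~$\eta\in\Omega(Z,Z')$ such that $\omega+d\eta$ is bounded.
\end{enumerate}
\end{lem}
\begin{proof}
\emph{Ad~1.} The maps $\Omega(\Delta^k)\to\Omega(\partial\Delta^k)$ are surjective~\cite[Section~10]{fht}. We fix linear sections and use them to extend forms over the non-degenerate simplices, one dimension at a time. This preserves boundedness.

\emph{Ad~2.} Let $b$ be a cochain that is bounded on~$Z'$ and for which $I\omega+db$ is bounded. After applying the natural projection to normalised cochains, we may assume that $b$ is normalised. Then $\eta':=Wb-h\omega$ is bounded on~$Z'$, and $\omega+d\eta'=W(I\omega+db)$ is bounded. We obtain~$\eta$ by subtracting a bounded extension of~$\eta'|_{Z'}$ from~$\eta'$.
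\end{proof}

\section{Preliminaries: moduli spaces as classifying spaces}\label{sec:moduli}

\begin{setup}\label{set:surface}
Let $S$ be a connected oriented surface of genus~$g$ with $n$~punctures, where $2g-2+n>0$. Let $\xi(S):=3g-3+n$, and let $\Gamma$ be the pure mapping class group of~$S$. A \emph{curve} is an isotopy class of essential non-peripheral simple closed curves, and $i(\cdot,\cdot)$ is the geometric intersection number. A \emph{multicurve} is a set of pairwise disjoint curves. Let $P$ be the set of \emph{pants decompositions}, i.e., of maximal multicurves. Let $\partial\Delta(P)\subset\Delta(P)$ consist of the tuples whose entries have a common curve, and let
\[ Z(S):=\Gamma\backslash\Delta(P),\qquad \partial Z(S):=\Gamma\backslash\partial\Delta(P). \]
\end{setup}

\begin{rem}\label{rem:basic}
We will use the following classical facts~\cite{primer,ivanovmcg}. The group~$\Gamma$ is generated by Dehn twists. It has a subgroup of finite index with a finite classifying space; in particular, its finite subgroups have bounded order. For all~$m,N\in\N$, there are only finitely many $\Gamma$-orbits of $m$-tuples of curves with pairwise intersection numbers at most~$N$.

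For a multicurve~$\sigma$, let $T_\sigma$ be the free abelian group generated by the twists about its curves. If $p\in P$, then $T_p$ has finite index in the stabiliser of~$p$. Moreover, $T_\sigma\cap T_\tau=T_{\sigma\cap\tau}$. Hence, all stabilisers of~$P$ are amenable, and \emph{every tuple outside~$\partial\Delta(P)$ has finite stabiliser}.
\end{rem}

Let $\Tbar$ be the augmented Teichm\"uller space of~$S$ with the Weil--Petersson metric. It is a complete CAT(0) space, on which $\Gamma$ acts isometrically with discrete orbits, and $\Gamma\backslash\Tbar$ is homeomorphic to~$\Mbar_{g,n}$. If $\sigma$ is the multicurve that is pinched at~$x\in\Tbar$, then $T_\sigma$ has finite index in the stabiliser of~$x$~\cite{wolpert,hubbardkoch}. Let $\cF\subset\Am$ be the family of all subgroups of~$\Gamma$ that fix a point of~$\Tbar$.

\begin{prop}\label{prop:model}
In the situation of Setup~\ref{set:surface}, there are isomorphisms
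\[ H^*(\Mbar_{g,n})\cong H^*(\Gamma\backslash E_{\cF}\Gamma)\cong H^*(Z(S)) \]
that are compatible with the maps to~$H^*(\cM_{g,n})\cong H^*(\Gamma)$. In particular, $H^*(Z(S))$ is finite-dimensional.
\end{prop}
\begin{proof}
The fixed sets in~$\Tbar$ of the groups in~$\cF$ are non-empty and convex. Thus, there is a $\Gamma$-map $E_{\cF}\Gamma\to\Tbar$. Conversely, each~$x\in\Tbar$ is the centre of an open ball that is disjoint from its translates by all elements not fixing~$x$. The images of finitely many such balls cover~$\Mbar_{g,n}$. Lifting a subordinate partition of unity, as in~\cite[Lemma~4.8]{loehsauer}, gives a $\Gamma$-map from~$\Tbar$ to the nerve of the translates of these balls. This nerve has isotropy in~$\cF$, and so we get a $\Gamma$-map $\Tbar\to E_{\cF}\Gamma$. Both compositions are $\Gamma$-homotopic to the identity, by the universal property and by geodesic homotopy, respectively. This proves the first isomorphism.

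The complex~$C_*(\Delta(P))$ and the cellular chain complex of~$E_{\cF}\Gamma$ consist of permutation modules with stabilisers in~$\cF$. For each~$H\in\cF$, both augmented complexes have an $H$-equivariant contraction: The space~$E_{\cF}\Gamma$ is $H$-contractible, and on~$\Delta(P)$ we can average the cone operators over a finite $H$-orbit in~$P$. By the usual induction over the degree, augmentation-preserving $\Gamma$-chain maps between such complexes exist and are unique up to $\Gamma$-chain homotopy. This gives the second isomorphism. Compatibility follows from the uniqueness up to homotopy of chain maps out of a free resolution.
\end{proof}

\section{Preliminaries: curve graphs}\label{sec:curves}

In this section and the next two, we are in the situation of Setup~\ref{set:surface} with~$\xi(S)\geq2$. All constants may depend on~$S$.

\subsection{Tight geodesics}

The curve graph~$\cC(S)$, with its metric~$d$, is hyperbolic~\cite{mm1}. We write $(a|b)_u$ for the Gromov product and fix an integer~$\delta\geq1$ such that on any geodesics from~$u$ to~$a$ and from~$u$ to~$b$, the points at distance~$t\leq(a|b)_u$ from~$u$ are $\delta$-close.

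Any two curves are joined by a member of the $\Gamma$-invariant class of \emph{tight} geodesics~\cite{mm2}. Let $G_r(a,b)$ be the set of all vertices of tight geodesics that start $r$-close to~$a$ and end $r$-close to~$b$.

\begin{thm}[\protect{\cite[Theorem~1.2]{bowditch}}]\label{thm:tight}
For every~$r\in\N$, there are~$L_0,J_0\in\N$ with the following property: If $c$ is a vertex of a tight geodesic from~$a$ to~$b$ with $d(c,a),d(c,b)\geq L_0$, then at most~$J_0$ elements of~$G_r(a,b)$ are $2\delta$-close to~$c$.
\end{thm}

\subsection{Subsurface projections}

A \emph{domain} is an isotopy class of connected essential subsurfaces~$Y\subset S$ such that $\xi(Y)\geq1$ or $Y$ is an annulus about a curve; for annuli, we set~$\xi(Y):=0$. The multicurve~$\partial Y$ is non-empty unless~$Y=S$. We write $Y\subset W$ and call $Y$ \emph{nested} in~$W$ if $Y=W$, or if $Y$ can be isotoped into~$W$ and is not an annulus about a curve of~$\partial W$. Proper nesting decreases~$\xi$.

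Let $\pi_Y$ be the subsurface projection to the curve graph~$\cC(Y)$, and let $d_Y(x,z)$ be the diameter of~$\pi_Y(x)\cup\pi_Y(z)$. A multicurve \emph{cuts}~$Y$ if its projection is non-empty; it then cuts every domain in which $Y$ is nested. Two domains \emph{overlap} if the boundary of each cuts the other. The multicurve~$\partial Y$ cuts~$W$ if and only if $Y\subsetneq W$ or $Y$ and~$W$ overlap.

Let $\Mark$ be the graph of complete clean markings~\cite{mm2}. It is connected and locally finite, and $\Gamma$ acts on it properly and cocompactly. For a finite set~$F$ of markings, let $\hull_Y(F)$ be the union of all geodesics between points of~$\pi_Y(F)$. Let $\Hull_\theta(F)$ be the set of markings~$z$ such that $\pi_Y(z)$ is $\theta$-close to~$\hull_Y(F)$ for all~$Y$.

\begin{thm}[\cite{mm1,mm2,behrstock,bkmm}]\label{thm:proj}
There is a constant~$E$ such that the following hold.
\begin{enumerate}
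\item All~$\cC(Y)$ are $E$-hyperbolic. If $\sigma,\tau$ are multicurves cutting~$Y$ with $i(\sigma,\tau)=0$, then $d_Y(\sigma,\tau)\leq E$.
\item \emph{(Behrstock's inequality)} If $Y$ and~$W$ overlap and $z$ is a marking or a multicurve cutting both, then $d_Y(z,\partial W)\leq E$ or $d_W(z,\partial Y)\leq E$.
\item \emph{(Bounded geodesic image)} If $Y\subsetneq W$ and $x,z$ are markings with $d_Y(x,z)>E$, then every geodesic from~$\pi_W(x)$ to~$\pi_W(z)$ has a vertex that does not cut~$Y$.
\item \emph{(Distance formula)} The distance between markings~$x,z$ and the number~$\sup_Yd_Y(x,z)$ are bounded in terms of each other. For a curve~$c$, the same holds for~$i(c,z)$ and the supremum of~$d_Y(c,z)$ over all~$Y$ cut by~$c$.
\item \emph{(Projection to product regions)} For every marking~$z$ and every multicurve~$\sigma$, there is a marking~$x$ with $d_Y(x,\sigma)\leq E$ if $\sigma$ cuts~$Y$, and $d_Y(x,z)\leq E$ otherwise.
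\item \emph{(Projection to hulls)} For every finite non-empty set~$F$ of markings, there is a map $g_F\colon\Mark\to\Mark$ such that, for all $z$ and~$Y$, the set $\pi_Y(g_F(z))$ is close to a point of~$\hull_Y(F)$ nearest to~$\pi_Y(z)$, with a constant depending only on~$|F|$.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:str}
There are constants $\theta_0\leq\theta_1\leq\cdots$ and a chain endomorphism $\str$ of~$C_*(\Delta(\Mark))$ that is the identity in degree~$0$ such that each $\str(x_0,\dots,x_k)$ is a combination of tuples of diameter at most~$\theta_k$ with entries in~$\Hull_{\theta_k}(\{x_0,\dots,x_k\})$.
\end{lem}
\begin{proof}
We proceed by induction on~$k$. Let $F:=\{x_0,\dots,x_k\}$ and consider the reduced cycle $y:=\str(\partial(x_0,\dots,x_k))$. As $\Gamma$ virtually has a finite classifying space, $y$ bounds a chain~$y'$ whose tuples have diameter bounded in terms of~$\theta_{k-1}$ and~$k$. By parts (1), (4), and~(6) of Theorem~\ref{thm:proj}, the map~$g_F$ sends sets of bounded diameter to sets of bounded diameter and moves the points of~$\Hull_{\theta_{k-1}}(F)$ by a bounded amount. Hence, we can define $\str(x_0,\dots,x_k)$ as the sum of~$g_F(y')$ and the prism between $g_F(y)$ and~$y$.
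\end{proof}

\section{Cutting along the curve graph}\label{sec:cut}

The \emph{diameter} of a set or tuple of pants decompositions is the diameter of their union in~$\cC(S)$. For~$R\geq2$, let $\Delta_R(P)\supset\partial\Delta(P)$ consist of the tuples of diameter at most~$R$. The goal of this section is the following version of Mineyev's straightening:

\begin{prop}\label{prop:cut}
For every~$k\geq2$, there are~$R\geq2$ and a $\Gamma$-chain map $\varphi\colon C_{\leq k}(\Delta(P))\to C_{\leq k}(\Delta_R(P))$ that is the identity on~$\partial\Delta(P)$ and is bounded in the degrees~$2,\dots,k$.
\end{prop}

\subsection{Random paths}

We apply Theorem~\ref{thm:tight} with~$r:=11\delta$ and put $G:=G_r$, $L:=L_0+100\delta$, and $M:=100L$. We will use two consequences of hyperbolicity:
\begin{itemize}
\item[(H1)] Let $v$ lie on a geodesic whose ends are $16\delta$-close to~$a$ and~$b$, and let $d(v,a),d(v,b)\geq L$. Then $v$ is $2\delta$-close to every geodesic from~$a$ to~$b$.
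\item[(H2)] Fix a target~$b$ and call $d(\cdot,b)$ the \emph{level}. Let $u_0,u_1,\dots$ be curves such that $u_{j+1}$ is $2\delta$-close to a geodesic from~$u_j$ to~$b$ and such that the level drops by at least~$5\delta$ in each step. Then each~$u_j$ is $5\delta$-close to the point of the same level on any given geodesic from~$u_0$ to~$b$.
\end{itemize}
The first is thinness of quadrilaterals. For the second, note that $u_{j+1}$ is $4\delta$-close to the point of its level on a geodesic from~$u_j$ to~$b$; inductively, this point is $\delta$-close to the corresponding point of the given geodesic.

By~(H1) and Theorem~\ref{thm:tight}, there is a~$J\in\N$ such that, for all~$a,b$, at most~$J$ curves~$v\in G(a,b)$ satisfy $L\leq d(a,v)\leq3M$ and $d(v,b)\geq L$. In the following, $C$ and~$\varepsilon$ denote positive constants that only depend on~$S$.

\begin{lem}[directions]\label{lem:direction}
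To all curves~$u,b$ with $d(u,b)\geq2M$ one can assign, $\Gamma$-equivariantly, a finitely supported probability measure~$f(u,b)$ on the sphere of radius~$M$ around~$u$ such that:
\begin{enumerate}
\item The support of~$f(u,b)$ is $5\delta$-close to the point at distance~$M$ from~$u$ on any geodesic from~$u$ to~$b$.
\item We have $|f(u,b)-f(u,b')|_1\leq C\cdot e^{-\varepsilon\cdot(b|b')_u}$.
\end{enumerate}
\end{lem}
\begin{proof}
We use~$u$ as the target and run the following Markov chain from~$b$: From a curve~$a$ of level~$\ell\geq2M$, it moves to a uniformly distributed element of~$G(a,u)$ of level~$M(\lfloor\ell/M\rfloor-1)$. There is at least one such element and, by~(H1), there are at most~$J$. The chain ends on level~$M$, and we let $f(u,b)$ be its final distribution.

\emph{Ad~1.} This follows from (H1) and~(H2).

\emph{Ad~2.} The chains from $b$ and~$b'$ both visit each level in $M\Z\cap[2M,(b|b')_u-M]$. On such a level, their positions $a$ and~$a'$ are $11\delta$-close by~(H2). Thus, a tight geodesic from~$a$ to~$u$ lies in~$G(a,u)\cap G(a',u)$, and the next steps can be coupled to agree with probability at least~$1/J$. Once the chains agree, we let them move together.
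\end{proof}

The \emph{random path from~$a$ towards~$b$} is the following Markov chain, where levels refer to~$b$. It starts at~$a$ and stops when its level is less than~$2M$. From any other position~$u$, it draws a curve~$w$ according to~$f(u,b)$ and moves to a uniformly distributed element of
\[ T(u,w):=\bigl\{v\in G(u,w)\bigm| L\leq d(u,v)\leq10L\bigr\}. \]
This set is non-empty and has at most~$J$ elements. By Lemma~\ref{lem:direction} and~(H1), each~$v\in T(u,w)$ is $2\delta$-close to a geodesic from~$u$ to~$b$. So the level drops by an amount between $d(u,v)-4\delta$ and~$d(u,v)$, and (H2) applies. In particular, the distance from~$a$ increases in each step. Moreover, following a tight geodesic from~$u$ to~$w$, we see that each integer in~$[L,9L]$ occurs as the drop with probability at least~$1/J$.

\begin{lem}[stability]\label{lem:coupling}
Let $a,a',b,b'$ be curves.
\begin{enumerate}
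\item Let $t:=(b|b')_a$. The random paths from~$a$ towards $b$ and~$b'$ can be coupled such that, for all~$s\in[0,t]$, with probability at least $1-Ce^{-\varepsilon s}$ they agree until they have left the ball of radius~$t-s$ around~$a$.
\item Let $t:=(a|a')_b$. The random paths from $a$ and~$a'$ towards~$b$ can be coupled such that, for all~$s\in[0,t]$, with probability at least $1-Ce^{-\varepsilon s}$ they agree from some vertex of level at least~$t-s$ on.
\end{enumerate}
\end{lem}
\begin{proof}
\emph{Ad~1.} We may assume~$s\geq2M$. At a common position~$u$ in this ball, we have $(b|b')_u\geq t-d(a,u)\geq s$. Hence, neither path has stopped, and by Lemma~\ref{lem:direction} the next steps can be coupled to differ with probability at most~$Ce^{-\varepsilon(t-d(a,u))}$. As $d(a,u)$ increases in each step, the sum of these probabilities is bounded by a geometric series.

\emph{Ad~2.} We first run the two paths independently. Let $\ell\in[3M,t]$ be an integer, and condition on both paths up to their first vertices of level at most~$\ell$. These vertices have level greater than~$\ell-10L$. Thus, with probability at least~$J^{-4}$, both paths reach the level~$\ell-12L$ in exactly two more steps. Their positions $u,u'$ on this level are $11\delta$-close by~(H2). By Lemma~\ref{lem:direction}, so are the curves $w,w'$ drawn next. Therefore, the vertex at distance~$5L$ from~$u$ on a tight geodesic from~$u$ to~$w$ lies in~$T(u,w)\cap T(u',w')$. In total, with conditional probability at least~$J^{-6}$, the paths share a vertex of level at least~$\ell-22L$. Applying this to $\ell=\lfloor t\rfloor,\lfloor t\rfloor-30L,\dots$ shows that they share a vertex of level at least~$t-s$ with probability at least~$1-Ce^{-\varepsilon s}$.

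For the coupling, we always advance a path whose current level is maximal, until both are at the same vertex; afterwards they move together. As levels decrease strictly, this procedure does not miss the first shared vertex.
\end{proof}

\subsection{A bicombing}

\begin{lem}\label{lem:bicombing}
There are~$R_1\geq2$ and a $\Gamma$-map $q\colon P^2\to C_1(\Delta_{R_1}(P))$ such that $\partial q(p,p')=p'-p$, the support of~$q(p,p')$ is uniformly close to a geodesic from~$p$ to~$p'$, and
\[ \sup_{p_0,p_1,p_2\in P}\bigl|q(p_0,p_1)+q(p_1,p_2)-q(p_0,p_2)\bigr|_1<\infty. \]
\end{lem}
\begin{proof}
Pairs~$(u,v)$ of curves with~$d(u,v)\geq3$ fill~$S$ and so have finite stabilisers. Hence, we can equivariantly choose finitely supported probability measures~$\lambda(u,v)$ on the set of pants decompositions containing~$u$.

Given~$p,p'\in P$, we draw curves $a\in p$ and $b\in p'$ uniformly, then the random path $u_0,\dots,u_m$ from~$a$ towards~$b$, and then $y_j$ according to~$\lambda(u_{j-1},u_j)$ for~$j\in\{1,\dots,m\}$. Let $Q(p,p')$ be the expected value of the $1$-chain given by the edge path $p,y_1,\dots,y_m,p'$, and let
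\[ q(p,p'):=\tfrac12\cdot\bigl(Q(p,p')-Q(p',p)\bigr). \]
Only the last property needs an argument. With indices in~$\Z/3$, we have
\[ q(p_0,p_1)+q(p_1,p_2)-q(p_0,p_2)=\tfrac12\cdot\sum_j\bigl(Q(p_j,p_{j+1})-Q(p_j,p_{j-1})\bigr). \]
We use the same curves~$a_j\in p_j$ in all six terms and set $t_j:=(a_{j-1}|a_{j+1})_{a_j}$. We split each path towards~$a_j$ into an initial and a final part at its first vertex of level at most~$t_j$ (or at its end, if there is none). The two initial parts starting at~$p_j$ occur with opposite signs, and so do the two final parts ending at~$p_j$.

We couple each of these six pairs by Lemma~\ref{lem:coupling}, drawing equal pants decompositions for equal steps. Because of~(H2) and $d(a_j,a_{j+1})=t_j+t_{j+1}$, the two parts then differ in at most~$C(s+1)$ edges with probability at least~$1-Ce^{-\varepsilon s}$, for every~$s\geq0$. Thus, the expected norm of their difference is uniformly bounded.
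\end{proof}

\subsection{Proof of Proposition~\ref{prop:cut}}

We let $\varphi$ be the identity on~$\partial\Delta(P)$, which includes all vertices. On the remaining edges, we set~$\varphi:=q$. In degree~$1$, the difference~$\varphi-q$ is bounded.

Let $j\geq2$ and let $s$ represent an orbit of $j$-simplices outside~$\partial\Delta(P)$. By Lemma~\ref{lem:bicombing} or by induction, the cycle~$y:=\varphi(\partial s)$ has bounded norm and consists of tuples of bounded diameter. Its vertices lie in the set~$X\subset P$ of pants decompositions within a fixed distance of the geodesics between the entries of~$s$. Here and below, all bounds only depend on~$j$.

By hyperbolicity, $X$ is uniformly quasi-isometric to a simplicial tree; let $f$ be such a quasi-isometry to the vertex set of the tree and let $f'$ be a quasi-inverse. On tuples of vertices of the tree, consider the chain map that fixes vertices, sends a pair to the simplicial $1$-chain of the segment between its entries, and vanishes in higher degrees. It kills all cycles of positive degree. On tuples of bounded diameter, it is homotopic to the identity through a bounded homotopy, carried by the full simplices on the spanned subtrees. This yields a filling of~$f(y)$. Applying~$f'$ and adding the prism between $f'f(y)$ and~$y$, we obtain a filling of~$y$ of bounded norm by tuples in~$X$ of bounded diameter.

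We define~$\varphi(s)$ as the average of this filling over the finite stabiliser of~$s$ and extend equivariantly. \qed

\section{Fillings of bounded diameter}\label{sec:fill}

For~$N\in\N$, let $K_N$ be the following simplicial complex on~$P$: A finite set of pants decompositions is a simplex if its members have a common curve or if all of their curves have pairwise intersection numbers at most~$N$. We use ordered chains, so that $C_*(K_N)\subset C_*(\Delta(P))$.

\begin{prop}\label{prop:fill}
For all $k\in\N$ and $R\geq2$, there are~$N\in\N$ and a bounded $\Gamma$-chain map $\psi\colon C_{\leq k}(\Delta_R(P))\to C_{\leq k}(K_N)$ that is the identity on~$\partial\Delta(P)$.
\end{prop}

\subsection{Ultrapowers}

We will not keep track of constants, and instead fix a non-principal ultrafilter on~$\N$. Until the end of Section~\ref{subsec:nerves}, curves, markings, domains, etc.\ are elements of the corresponding ultrapowers, i.e., sequences indexed by~$\nu\in\N$, up to equality for almost all~$\nu$. Constant sequences are called \emph{standard}. A number is \emph{finite} if it is bounded on almost all indices; a finite set is finite in the ordinary sense. Theorem~\ref{thm:proj} applies index by index.

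The \emph{block} of a marking~$z$ is the set~$\cC_z$ of all curves~$c$ for which $i(c,z)$ is finite. Equivalently, $d_Y(c,z)$ is finite for all~$Y$ cut by~$c$. The blocks are the translates of the set of standard curves by the ultrapower of~$\Gamma$. By Remark~\ref{rem:basic}, a finite set of curves lies in a block if and only if its pairwise intersection numbers are finite.

\begin{lem}\label{lem:blocks}
Let $D$ be a non-empty intersection of two or more distinct blocks. Then there is a curve~$b\in D$ with $i(b,c)=0$ for all~$c\in D$.
\end{lem}
\begin{proof}
We may assume that $D$ consists of standard curves. The subsurface filled by~$D$ is already filled by a finite subset~$D_0$. If $D_0$ filled~$S$, then every block containing~$D_0$ would equal the set of curves having finite intersection numbers with~$D_0$, which is impossible. Hence, this subsurface has a boundary curve~$b$ (for an annular component, this means its core). Its set of boundary curves is finite and depends equivariantly on~$D_0$. So $b$ lies in every block containing~$D_0$.
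\end{proof}

We fix an equivalence class~$\cG$ of curves under the relation of being at finite distance in the curve graph. From now on, all markings, blocks, and pants decompositions consist of curves from~$\cG$.

\subsection{Covering hulls}

Let $F$ be a finite non-empty set of markings. A domain~$Y$ is \emph{$F$-large} if $\pi_Y(F)$ has infinite diameter. Thus, $S$ is not $F$-large.

\begin{lem}\label{lem:large}
Let $W$ be a domain.
\begin{enumerate}
\item The set of $F$-large domains nested in~$W$ has only finitely many maximal elements.
\item Let $\sigma$ be a multicurve cutting~$W$. There is a finite set~$\cW(W,\sigma)$ of $F$-large domains properly nested in~$W$ such that every $F$-large $Y\subsetneq W$ with $d_W(\partial Y,\sigma)\leq2E$ is nested in one of them.
\item If $Y$ is $F$-large and $\partial Y$ cuts~$W$, then $\pi_W(\partial Y)$ is at finite distance from~$\hull_W(F)$.
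\end{enumerate}
\end{lem}
\begin{proof}
For each pair in~$F$, we choose a geodesic between the projections to~$\cC(W)$. If $Y\subsetneq W$ is $F$-large, then some vertex~$v$ of one of these geodesics does not cut~$Y$, by Theorem~\ref{thm:proj}(3). Then $d_W(v,\partial Y)\leq E$, and $Y$ is the annulus about~$v$ or is nested in a component of~$W\setminus v$.

\emph{Ad~1.} This is clear if $W$ is $F$-large or an annulus. Otherwise, there are only finitely many vertices~$v$, and we use induction on~$\xi(W)$.

\emph{Ad~2.} Only finitely many of the vertices~$v$ satisfy $d_W(v,\sigma)\leq3E$. We apply the first part to the corresponding annuli and components.

\emph{Ad~3.} For~$Y\subsetneq W$, we have just seen this. If $Y$ and~$W$ overlap, then $d_Y(x,\partial W)$ is infinite for some~$x\in F$, and so $d_W(x,\partial Y)\leq E$.
\end{proof}

\begin{lem}\label{lem:active}
Let $z$ be a marking and let $\sigma\subset\cG$ be a multicurve with $\sigma\not\subset\cC_z$. Then $\sigma$ cuts a domain~$V$ such that $d_V(z,\sigma)$ is infinite and $\partial V\subset\cC_z$.
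\end{lem}
\begin{proof}
Let $x$ be as in Theorem~\ref{thm:proj}(5). The $\{x,z\}$-large domains are precisely the domains~$V$ cut by~$\sigma$ for which $d_V(z,\sigma)$ is infinite. Such domains exist, and finitely many of them are maximal. For two maximal ones, we write $V\prec V'$ if they overlap and $d_{V'}(z,\partial V)$ is finite.

This irreflexive relation is the usual time order; we check transitivity. Let $V\prec V'\prec V''$. Then $d_{V''}(x,\partial V')$ is infinite, so $d_{V'}(x,\partial V'')\leq E$, and so $d_{V'}(\partial V,\partial V'')$ is infinite. Hence, $\partial V$ and~$\partial V''$ intersect, and $V$ and~$V''$ overlap. Behrstock's inequality gives $d_{V''}(\partial V,\partial V')\leq E$. Therefore, $V\prec V''$.

Let $V$ be $\prec$-minimal and assume that $\partial V\not\subset\cC_z$. Then $d_Y(z,\partial V)$ is infinite for some~$Y$ cut by~$\partial V$. By Lemma~\ref{lem:large}(3), the domain~$Y$ is $\{x,z\}$-large, and hence nested in a maximal such domain~$V'$. As $V$ is maximal, it overlaps both $Y$ and~$V'$. Thus, $d_V(z,\partial Y)\leq E$ and $d_V(\partial Y,\partial V')\leq E$. This shows~$V'\prec V$, a contradiction.
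\end{proof}

\begin{lem}[covering lemma]\label{lem:cover}
There is a finite set~$\Sigma\subset\cG$ that meets~$\cC_z$ for all markings~$z$ that lie in~$\Hull_\theta(F)$ for some finite~$\theta$.
\end{lem}
\begin{proof}
If no domain is $F$-large, then all these markings have the same block. Otherwise, let $\cW_0$ be the set of maximal $F$-large domains, and let $\cW_{j+1}$ be the union of~$\cW_j$ and all sets~$\cW(W,\partial W')$, where $W,W'\in\cW_j$ and $\partial W'$ cuts~$W$. Let $\Sigma$ be the set of boundary curves of the members of~$\cW_{\xi(S)}$. By Lemma~\ref{lem:large}, this is a finite subset of~$\cG$.

Assume that $z\in\Hull_\theta(F)$ satisfies $\cC_z\cap\Sigma=\emptyset$. We call an $F$-large domain~$V$ \emph{active} if~$\partial V\subset\cC_z$. No~$W\in\cW_{\xi(S)}$ is active. For each such~$W$, Lemma~\ref{lem:active} yields a domain~$V_W$ cut by~$\partial W$ such that $d_{V_W}(z,\partial W)$ is infinite and $\partial V_W\subset\cC_z$. By Lemma~\ref{lem:large}(3), the domain~$V_W$ is $F$-large and thus active. In particular, active domains exist.

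We claim that for~$j\in\{0,\dots,\xi(S)\}$, every active domain is nested in some~$W\in\cW_j$ with $\xi(W)\leq\xi(S)-1-j$. For $j=\xi(S)$, this is the desired contradiction.

The claim holds for~$j=0$. Suppose that it holds for some~$j<\xi(S)$, and let $V$ be active and nested in such a~$W\in\cW_j$. We only need to consider the case $\xi(W)=\xi(S)-1-j$. As $W$ is not active, $V\subsetneq W$. The active domain~$V_W$ is nested in some~$W'\in\cW_j$ with~$\xi(W')\leq\xi(W)$. The multicurve~$\partial W$ cuts $V_W$ and~$W'$, and $W$ cannot be properly nested in either of them. Hence, both overlap~$W$.

Moreover, $\partial V$ does not cut~$V_W$: Otherwise, both $d_{V_W}(z,\partial V)$ and $d_{V_W}(\partial V,\partial W)$ would be finite. In particular, $i(\partial V,\partial V_W)=0$, and so
\[ d_W(\partial V,\partial W')\leq d_W(\partial V,\partial V_W)+d_W(\partial V_W,\partial W')\leq2E. \]
Therefore, $V$ is nested in a member of~$\cW(W,\partial W')$, which proves the claim for~$j+1$.
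\end{proof}

\subsection{Nerves}\label{subsec:nerves}

Let $\cN$ be the simplicial complex on~$\cG$ whose simplices are the finite sets contained in a block. Let $\cK$ be the simplicial complex whose simplices are the finite sets of pants decompositions that have a common curve or whose curves all lie in a single block.

\begin{lem}\label{lem:N}
The complex~$\cN$ is acyclic.
\end{lem}
\begin{proof}
Let $\cN_0$ be the full subcomplex on a finite non-empty set~$\Sigma_0\subset\cG$, and let $k:=|\Sigma_0|$. For each simplex~$\eta$ of~$\cN_0$, we choose a marking~$x_\eta$ whose block contains~$\eta$. Let $F$ be the set of these markings, let $\Sigma\supset\Sigma_0$ be as in Lemma~\ref{lem:cover}, and let $\cN_1$ be the full subcomplex on~$\Sigma$. We show that $\cN_0\to\cN_1$ is zero on reduced homology.

We represent these data by sequences $x_{\eta,\nu}$, $F_\nu$, and $(c_\nu)_\nu$ for~$c\in\Sigma$. There is a~$D\in\N$ such that, for almost all~$\nu$, every ordinary marking $z\in\Hull_{\theta_k}(F_\nu)$ admits a~$c(z)\in\Sigma$ with $i(c(z)_\nu,z)\leq D$; otherwise, a sequence of counterexamples would contradict Lemma~\ref{lem:cover}. By Theorem~\ref{thm:proj}(4), there is then a~$D'\in\N$ such that, for almost all~$\nu$:
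\begin{itemize}
\item If $z,z'\in\Hull_{\theta_k}(F_\nu)$ are $\theta_k$-close, then $i(c(z)_\nu,c(z')_\nu)\leq D'$.
\item If $\eta_0\subset\dots\subset\eta_j$ and $z\in\Hull_{\theta_k}(\{x_{\eta_0,\nu},\dots,x_{\eta_j,\nu}\})$, then we have $i(c(z)_\nu,b_\nu)\leq D'$ for all~$b\in\eta_0$.
\end{itemize}
For the second point, note that in every domain cut by~$b_\nu$, the projections of all of these~$x_{\eta_l,\nu}$, and hence that of~$z$, are uniformly close to the projection of~$b_\nu$. We fix such an index~$\nu$ for which, in addition, $i(b_\nu,c_\nu)>D'$ holds whenever $b,c\in\Sigma$ have infinite intersection number.

By Lemma~\ref{lem:str} and the first point, applying $\str$ and then $z\mapsto c(z)$ defines a chain map $C_{\leq k}(\Delta(F_\nu))\to C_{\leq k}(\cN_1)$. We precompose it with the map~$\eta\mapsto x_{\eta,\nu}$ on the barycentric subdivision of~$\cN_0$. The composition is zero on reduced homology because $\Delta(F_\nu)$ is acyclic.

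By the second point, the composition maps each flag $\eta_0\subset\dots\subset\eta_j$ into the closed star of~$\eta_0$ in~$\cN_1$. These stars form an acyclic carrier, which also carries every map that sends each~$\eta$ to one of its vertices. So the composition induces the same map on homology as the inclusion~$\cN_0\to\cN_1$.
\end{proof}

\begin{lem}\label{lem:K}
The complex~$\cK$ is acyclic.
\end{lem}
\begin{proof}
Let $\cL$ be the nerve of the cover of~$\cN$ by the full simplices on the blocks. By the nerve theorem and Lemma~\ref{lem:N}, it is acyclic. We call simplices $\rho$ of~$\cK$ and $\beta$ of~$\cL$ \emph{related} if $\bigcap\beta$ contains a common curve of the members of~$\rho$ or contains all curves of all members of~$\rho$. This relation passes to faces, and so the related pairs span a double complex. By the two spectral sequences of this double complex, it suffices to show that the simplices related to any fixed $\rho$ or~$\beta$ form an acyclic complex.

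We fix~$\rho$. If its members have no common curve, we obtain the full simplex on the non-empty set of blocks containing all curves of~$\rho$. Otherwise, we obtain the complex of all~$\beta$ such that $\bigcap\beta$ meets the multicurve~$\bigcap\rho$. This is a cone, with any block containing~$\bigcap\rho$ as its apex.

We fix~$\beta$ and set~$D:=\bigcap\beta$. The related simplices form the union of the full simplices on the sets
\[ P_c:=\{p\mid c\in p\}\quad\text{for~$c\in D$},\qquad P^D:=\{p\mid p\subset D\}. \]
If $D$ is a single block, then every multicurve in~$D$ extends to a pants decomposition in~$D$. So the nerve of these sets is a cone with apex~$P^D$. Otherwise, let $b$ be as in Lemma~\ref{lem:blocks}. Then $P^D\subset P_b$, and the nerve is a cone with apex~$P_b$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:fill}}

We return to ordinary pants decompositions. A non-empty subset~$X\subset P$ is \emph{$N$-small} if its cardinality and its diameter are at most~$N$. We write $K_N|X$ for the full subcomplex on~$X$.

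For every~$N$, there is an~$N'\geq N$ such that each $N$-small set~$X$ lies in an $N'$-small set~$X'$ for which $K_N|X\to K_{N'}|X'$ is zero on reduced homology. Indeed, assume that $X_\nu$ is a counterexample for~$N'=N+\nu$. The complexes~$K_N|X_\nu$ define a finite subcomplex of~$\cK$, for a suitable class~$\cG$. By Lemma~\ref{lem:K}, its reduced homology dies in a larger finite subcomplex of~$\cK$. For almost all~$\nu$, this subcomplex contradicts the choice of~$X_\nu$.

There are only finitely many isomorphism types of simplicial complexes with at most~$N'$ vertices. Hence, each reduced $j$-cycle~$y$ of~$K_N|X$ has a filling in~$K_{N'}|X'$ of norm at most~$C(N,j)\cdot|y|_1$.

We now construct $\psi$ and constants~$N_j$ such that, for each $j$-simplex~$s$ of~$\Delta_R(P)$, the chain~$\psi(s)$ has norm at most~$N_j$ and lies in~$K_{N_j}|X$ for an $N_j$-small set~$X$ containing the entries of~$s$. On~$\partial\Delta(P)$, we take the identity. For a representative~$s$ of any other orbit, we fill~$\psi(\partial s)$ as above, average over the stabiliser of~$s$, and extend equivariantly. These stabilisers have bounded order (Remark~\ref{rem:basic}), so that $N_j$ exists. \qed

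\section{Proof of Theorem~\ref{thm:main}}\label{sec:mainproof}

We first combine the last two sections to show that boundedness can be tested on the boundary. We then construct bounded representatives on all boundary strata in a compatible way.

\subsection{The boundary is in control}

\begin{thm}\label{thm:control}
In the situation of Setup~\ref{set:surface}, the subset~$\partial Z(S)$ controls~$Z(S)$.
\end{thm}
\begin{proof}
If~$\xi(S)=0$, then $Z(S)$ is a point. Let $\xi(S)\geq1$ and let $a$ be a $\Gamma$-invariant $k$-cocycle on~$\Delta(P)$ that is bounded on~$\partial\Delta(P)$.
\begin{itemize}
\item Let~$k\leq1$. For~$k=0$, the cocycle is constant. For~$k=1$, the map $\gamma\mapsto a(p,\gamma p)$ is a homomorphism $\Gamma\to\R$ that does not depend on~$p$. It vanishes on all Dehn twists and so is zero. As $\Gamma\backslash P$ is finite, $a$ is bounded.

\item Let $k\geq2$ and~$\xi(S)=1$. Then $\partial\Delta(P)$ consists of constant tuples, on which every invariant cochain is bounded. As $\Mbar_{g,n}\cong S^2$, it suffices by Proposition~\ref{prop:model} to find a bounded cocycle that is non-zero in~$H^2(Z(S))$. The group~$\Gamma$ acts on~$P=\Q\cup\{\infty\}$ through a subgroup of finite index in~$\mathrm{PSL}_2(\Z)$, and we take the orientation cocycle of the circle. If it had a $\Gamma$-invariant primitive, then averaging would give an antisymmetric $\mathrm{PSL}_2(\Z)$-invariant one. Such a cochain vanishes on all Farey edges, whereas the orientation cocycle is non-zero on~$(0,1,\infty)$.

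\item Let $k\geq2$ and~$\xi(S)\geq2$. We choose $\varphi$ and~$\psi$ as in Propositions~\ref{prop:cut} and~\ref{prop:fill}. Outside~$\partial\Delta(P)$, the complex~$K_N$ has only finitely many orbits of ordered $k$-simplices (Remark~\ref{rem:basic}). Hence, $a\circ\psi\circ\varphi$ is bounded.

Moreover, $\psi\varphi$ is the identity on~$\partial\Delta(P)$, all other tuples have finite stabilisers, and $\Delta(P)$ is acyclic. Thus, by induction over the degree, there is a $\Gamma$-map~$h$ of degree~$1$ that vanishes on~$\partial\Delta(P)$ and satisfies $\psi\varphi-\id=\partial h+h\partial$ up to degree~$k$. Then $a\circ\psi\circ\varphi=a+d(a\circ h)$. \qedhere
\end{itemize}
\end{proof}

\subsection{Induction over the strata}

Let $\sigma$ be a non-empty multicurve on~$S$, and let $Y_1,\dots,Y_m$ be the components of~$S\setminus\sigma$, viewed as punctured surfaces. The pants decompositions containing~$\sigma$ correspond to $m$-tuples of pants decompositions of the~$Y_l$. This gives a simplicial map
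\[ Z(\sigma):=Z(Y_1)\times\dots\times Z(Y_m)\longrightarrow\partial Z(S). \]
The stabiliser of~$\sigma$ in~$\Gamma$ acts on~$Z(\sigma)$ through a finite group~$G_\sigma$. Let $\partial_lZ(\sigma)$ be the subset obtained by replacing the $l$-th factor with~$\partial Z(Y_l)$, and let $\partial Z(\sigma):=\bigcup_l\partial_lZ(\sigma)$.

Given subcomplexes $A(Y)\subset\Omega_b(Z(Y))$ for all surfaces with $\xi(Y)<\xi(S)$, we set
\[ A(\sigma):=A(Y_1)\otimes\dots\otimes A(Y_m)\subset\Omega_b(Z(\sigma)). \]
Let $A(\partial S)$ be the complex of all forms on~$\partial Z(S)$ whose pull-back to~$Z(\sigma)$ lies in~$A(\sigma)$ for every non-empty~$\sigma$. These forms are bounded because there are only finitely many orbits of multicurves.

\begin{prop}\label{prop:induction}
One can assign to each surface~$S$ as in Setup~\ref{set:surface} a subcomplex $A(S)\subset\Omega_b(Z(S))$, compatibly with orientation-preserving homeomorphisms, such that:
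\begin{enumerate}
\item The inclusion $A(\partial S)\to\Omega(\partial Z(S))$ is a quasi-isomorphism, and $H^*(\partial Z(S))$ is finite-dimensional.
\item Restriction maps~$A(S)$ onto~$A(\partial S)$.
\item The inclusion $A(S)\to\Omega(Z(S))$ is a quasi-isomorphism.
\end{enumerate}
\end{prop}
\begin{proof}
We argue by induction on~$\xi(S)$. If~$\xi(S)=0$, then $\partial Z(S)$ is empty and we take~$A(S):=\R$. Let~$\xi(S)\geq1$. For surfaces~$Y$ with $\xi(Y)<\xi(S)$, let $A^\circ(Y)$ be the kernel of $A(Y)\to A(\partial Y)$. By the five lemma, $A^\circ(Y)\to\Omega(Z(Y),\partial Z(Y))$ is a quasi-isomorphism, and the cohomology is finite-dimensional by~(1) and Proposition~\ref{prop:model}. Hence, by the K\"unneth theorem,
\begin{equation}\label{eq:kuenneth}
A^\circ(\sigma):=A^\circ(Y_1)\otimes\dots\otimes A^\circ(Y_m)\longrightarrow\Omega\bigl(Z(\sigma),\partial Z(\sigma)\bigr)
\end{equation}
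is a quasi-isomorphism of complexes with finite-dimensional cohomology.

\emph{Ad~1.} Let $A(\partial\sigma)$ consist of the forms on~$\partial Z(\sigma)$ whose pull-back to~$Z(\tau)$ lies in~$A(\tau)$ for all~$\tau\supsetneq\sigma$. We first show that restriction gives an exact sequence
\begin{equation}\label{eq:exact}
0\longrightarrow A^\circ(\sigma)\longrightarrow A(\sigma)\longrightarrow A(\partial\sigma)\longrightarrow0.
\end{equation}
The restriction lands in~$A(\partial\sigma)$ by~(2) for the~$Y_l$. Let $\omega\in A(\partial\sigma)$ and fix~$l$. For each non-empty multicurve~$\tau$ on~$Y_l$, we expand the pull-back of~$\omega$ to~$Z(\sigma\cup\tau)$ in a fixed basis of~$\bigotimes_{j\neq l}A(Y_j)$, with coefficients in~$A(\tau)$. As there are finitely many orbits of such~$\tau$, only finitely many basis elements occur. By injectivity of the cross product, the coefficients of each basis element fit together to a form on~$\partial Z(Y_l)$. Hence,
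\[ \omega|_{\partial_lZ(\sigma)}\in A(Y_1)\otimes\dots\otimes A(\partial Y_l)\otimes\dots\otimes A(Y_m). \]
Using injectivity once more, we see that $A(\partial\sigma)$ is the space of all $m$-tuples of such tensors that agree pairwise after restriction. We now choose linear splittings $A(Y_l)\cong A^\circ(Y_l)\oplus A(\partial Y_l)$. They decompose~$A(\sigma)$ into $2^m$~summands and identify this space of $m$-tuples with the sum of all summands other than~$A^\circ(\sigma)$. This proves~\eqref{eq:exact}.

For~$j\geq1$, let $Z^j\subset Z(S)$ be the image of the tuples with at least $j$~common curves. Let $A^j$ consist of the forms on~$Z^j$ whose pull-backs lie in~$A(\sigma)$ whenever~$|\sigma|\geq j$. Then $Z^j$ is obtained from~$Z^{j+1}$ by attaching $G_\sigma\backslash Z(\sigma)$ along~$G_\sigma\backslash\partial Z(\sigma)$, where $\sigma$ runs through representatives of the orbits of multicurves with $j$~curves. By~\eqref{eq:exact} and averaging over~$G_\sigma$, the sequence
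\[ 0\longrightarrow\bigoplus_\sigma A^\circ(\sigma)^{G_\sigma}\longrightarrow A^j\longrightarrow A^{j+1}\longrightarrow0 \]
is exact. It maps to the exact sequence
\[ 0\longrightarrow\bigoplus_\sigma\Omega\bigl(Z(\sigma),\partial Z(\sigma)\bigr)^{G_\sigma}\longrightarrow\Omega(Z^j)\longrightarrow\Omega(Z^{j+1})\longrightarrow0. \]
As $Z^{\xi(S)+1}=\emptyset$ and $Z^1=\partial Z(S)$, the first part follows from~\eqref{eq:kuenneth} by downward induction on~$j$.

\emph{Ad~2 and~3.} We consider
\[ B:=\bigl\{\omega\in\Omega(Z(S))\bigm|\omega|_{\partial Z(S)}\in A(\partial S)\bigr\},\qquad B_b:=B\cap\Omega_b(Z(S)). \]
Both complexes map onto~$A(\partial S)$, by Lemma~\ref{lem:forms}(1). The first part and the five lemma show that $H^*(B)\cong H^*(Z(S))$. By Theorem~\ref{thm:control} and Lemma~\ref{lem:forms}(2), the map $H^*(B_b)\to H^*(B)$ is surjective.

It remains to remove its kernel. A class in the kernel restricts to zero in $H^*(\partial Z(S))\cong H^*(A(\partial S))$. Therefore, it has a representative in~$B_b$ that vanishes on~$\partial Z(S)$. The full mapping class group of~$S$ acts on all of these complexes through a finite group. So we can choose an invariant graded subspace~$U\subset B_b$ of such representatives that maps isomorphically to the kernel. As $U$ injects into cohomology, there is a cochain retraction $B_b\to U$, which we make equivariant by averaging.

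Let $A(S)$ be the kernel of this retraction. Then $B_b=A(S)\oplus U$ as complexes, which implies (2) and~(3). By equivariance, we can transport~$A(S)$ unambiguously to all surfaces homeomorphic to~$S$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Propositions~\ref{prop:amenable} and~\ref{prop:model} show that the comparison map factors through $H^*(Z(S))\cong H^*(\Mbar_{g,n})$. By Proposition~\ref{prop:induction}(3), every class in~$H^*(Z(S))$ is represented by a bounded form and thus, after integration, by a bounded cocycle. This proves the last statement of the theorem and the equivalence of (1) and~(3).

The implication from~(1) to~(2) is the admissibility of the family~$\Am$ \cite[Proposition~5.2]{loehsauer}: Every class in~$H_b^*(\Gamma)$ comes from an invariant bounded cocycle on~$E_{\Am}\Gamma$, and the invariant cochains of a $\Gamma$-CW-complex compute the cohomology of the orbit space. Because $\cF\subset\Am$, there is a $\Gamma$-map $E_{\cF}\Gamma\to E_{\Am}\Gamma$. So (2) implies~(3) by Proposition~\ref{prop:model}.

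Finally, for a smooth variety, $W_kH^k$ is the image of the cohomology of any smooth compactification~\cite[Corollaire~3.2.17]{deligne}. As $\Mbar_{g,n}$ is the quotient of a smooth projective variety by a finite group~\cite{boggipikaart}, taking invariants shows that (3) and~(4) are equivalent. \qed

\section{The case of $\ell^1$-homology}\label{sec:l1}

We deduce Theorem~\ref{thm:mainl1} from Theorem~\ref{thm:main}.

If~$\|\alpha\|_1=0$, then all bounded classes evaluate to zero on~$\alpha$. By Theorem~\ref{thm:main}, all classes in~$H^k(\Mbar_{g,n})$ then evaluate to zero on the image of~$\alpha$. So (1) implies~(2).

If (2) holds, then $\alpha$ maps to zero in~$H_k(\Gamma\backslash E_{\cF}\Gamma)$ by Proposition~\ref{prop:model}. Hence, it also maps to zero in~$H_k(C_*(E_{\Am}\Gamma)_\Gamma)$ and in $H_k(C_*^{\ell^1}(E_{\Am}\Gamma)_\Gamma)$. The canonical map from~$H_k^{\ell^1}(\Gamma)$ to the last group is injective~\cite[Proposition~6.2]{loehsauer}. This gives~(3).

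If (3) holds, then a cycle representing~$\alpha$ is the boundary of an $\ell^1$-chain. Subtracting the boundaries of finite partial sums of this chain, we obtain representatives of~$\alpha$ of arbitrarily small norm. Thus, (3) implies~(1). \qed

\end{document}
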